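# The Boltzmann–Grad limit in a container, for the whole lifespan of the Boltzmann solution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the Boltzmann equation from hard-sphere dynamics in an arbitrary bounded $C^2$ domain of $\mathbb R^3$, with specular walls, rough walls, or any mixture of the two. The derivation holds on every time interval on which the Boltzmann solution has a Gaussian upper bound. The initial density must be positive, but it need not be small, continuous or close to equilibrium.

## 1. The result

Let $\Omega\subset\mathbb R^3$ be a bounded $C^2$ domain and let $\alpha\in[0,1]$. Spheres of diameter $\varepsilon$, with centres in $\overline\Omega$, move freely and collide elastically. A particle reaching $\partial\Omega$ keeps its speed. It is reflected specularly with probability $1-\alpha$, and otherwise leaves in a random direction with the cosine law. The case $\alpha=0$ is the Newtonian billiard.

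Put $\mu=\varepsilon^{-2}$. The initial state is grand canonical, with $N$-particle density proportional to
$$\frac{\mu^N}{N!}\prod_i f_0(x_i,v_i)\prod_{i<j}\mathbf 1_{|x_i-x_j|>\varepsilon}.$$
Let $\mu^kf_k^\varepsilon(t)$ be the expected density of ordered $k$-tuples of distinct particles at time $t$. Let $S_t$ be free transport with the above wall law, and set
$$Q(g,f)(v)=\iint((v_*-v)\cdot\omega)_+\,[g(v')f(v_*')-g(v)f(v_*)]\,d\omega\,dv_*,$$
where $v'=v+((v_*-v)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$.

**Theorem.** *Let $T>0$, and let $f\ge0$ solve*
$$f(t)=S_tf_0+\int_0^tS_{t-s}Q(f,f)(s)\,ds\qquad(0\le t\le T).$$
*Assume that $f_0>0$ almost everywhere and that $f\le Ce^{-\beta|v|^2}$ for some $C,\beta>0$. Then for every $k$,*
$$\lim_{\varepsilon\to0}\ \sup_{t\le T}\|f_k^\varepsilon(t)-f(t)^{\otimes k}\|_{L^1}=0.$$

### Previous results and what is new

Lanford [14] proved convergence for a short time; see also [10]. Deng, Hani and Ma reached the whole lifespan of a Gaussian-bounded solution in $\mathbb R^d$ [5] and in $\mathbb T^2,\mathbb T^3$ [6]; see the exposition [3]. Recent preprints treat higher-dimensional tori [12] and short-range potentials [7, 17]. None of these results has a boundary.

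With walls, the best results I know are those of Dolmaire [8], for the specular half-space, and Le Bihan [15], for a flat slab with $\alpha=1$. Both are limited to Lanford's short time.

To my knowledge, the theorem is the first long-time derivation of the nonlinear Boltzmann equation in a container. Since Gaussian-bounded data have local solutions, it also gives a Lanford theorem in every bounded $C^2$ domain, which appears to be new as well.

Kim and Lee [13] construct global Gaussian-bounded solutions for specular walls in uniformly convex $C^3$ domains. Their data are small weighted-$L^\infty$ perturbations of a Maxwellian with the same conserved quantities. For positive data of this kind, the theorem holds for every $T$.

Unlike [5, 6], I obtain no rate and I assume $f_0>0$. Walls that exchange energy with the gas are not covered.

### Method

The starting point is Le Bihan's idea [15] of giving each particle a two-sided tape of wall randomness. This makes the dynamics an invertible, measure-preserving flow. Here invertibility gives an exact formula for the weight $\lambda_t$ of inserting particles at a *positive* time. We propagate the factorization of $\lambda_t$ over short time layers.

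We do not estimate long chains of recollisions. Particles in uncontrolled clusters are treated as arbitrary moving obstacles. Proposition 7 bounds the rate at which such obstacles hit the other particles, and Gronwall's lemma shows that they remain negligible.

Time layering is inspired by [5], and dynamical clusters are used as in [2]. Combining a lower bound with conservation of mass goes back to Gallavotti [11].

## 2. Preliminaries

Rescale velocity and time so that $\beta=1$. Put $M(v)=e^{-|v|^2/2}$ and $w(v)=1+|v|^2$. For a finite configuration $Z$, let $|Z|$ be its cardinality and $W(Z)=\sum_Zw$ its *weight*.

### Tapes and lines

A *letter* is either a symbol $*$ or a point of $\mathbb T^2$, with law $(1-\alpha)\delta_*+\alpha\,\mathrm{Leb}$. A *tape* is a sequence $\xi\in(\{*\}\sqcup\mathbb T^2)^{\mathbb Z}$. Write $d\xi$ for the product law.

Describe an inward direction at the wall by $(\cos^2\vartheta,\phi/2\pi)\in\mathbb T^2$, where $\vartheta$ is its angle to the normal and $\phi$ its azimuth. The cosine law is uniform in these coordinates. The wall rule is: reflect specularly, add $\xi_0$ to these coordinates if $\xi_0\ne*$, and shift the tape.

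This rule does not depend on the origin of the azimuth. It is invertible and preserves speed and flux measure. Independent tapes produce the process of Section 1. It is a variant of the recording rule of [15], chosen to be injective for each fixed tape.

One-particle states are $z=(x,v,\xi)$, with the finite measure $m(dz)=M(v)\,dx\,dv\,d\xi$.

**Lemma 1.** *The $n$-sphere flow $\Phi_t$, $t\in\mathbb R$, is defined for $m^n$-almost every non-overlapping configuration. It has finitely many events in bounded time and preserves $m^n$ and $W$.*

*Proof* (compare [1] and [4, Ch. 6]). The boundary of configuration space consists of $C^2$ hypersurfaces meeting in codimension two. So almost every flight ends transversally on exactly one of them. Flights, collisions and the wall rule preserve the flux measure associated with $m^n$, which is finite. By Poincaré recurrence, successive flight times have infinite sum almost everywhere, in both time directions. The flow is the suspension of the event-to-event map. ∎

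We use $\Phi_t$ wherever the rules determine it, allowing simultaneous events that involve different particles. Configurations related by a collision are identified.

A *line* $y(t)=(x_y(t),v_y(t),\xi_y(t))$ is the trajectory of a single particle, wall reflections included. Identifying $y$ with $y(0)$ makes $m$ a measure on lines. The speed of a line is constant, and its geometric path does not depend on that speed. We have $S_tg=\int g\circ\Phi_{-t}\,d\xi$.

A line is *regular* if its speed is nonzero and it meets the wall finitely often during $[0,T]$, with directions neither tangent nor normal. Regular lines form an open set of full measure. Near a regular line, the flow between non-reflection times is $C^1$ in position, velocity and the letters read. The position trajectory is Lipschitz in these data, uniformly on $[0,T]$.

### The Boltzmann solution with tapes

Solve the linear equation
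$$g(t)=f_0\circ\Phi_{-t}+\int_0^tQ(g,f)(s)\circ\Phi_{s-t}\,ds$$
by iteration, with $Q$ acting at fixed $(x,\xi)$. For $\|g\|_a=\|e^{a|v|^2}g\|_\infty$ and $\frac12\le a'<a\le1$,
$$\|Q(g,f)\|_{a'}\le C(a-a')^{-1/2}\|g\|_a.$$
The $n$-th term therefore has $\|\cdot\|_{1/2}$-norm at most $C(CT)^nn^{n/2}/n!$, and the series converges. Iterating with the loss term in an exponential factor shows that $g\ge0$.

Each term depends only on the letters of negative index, while forward motion reads only the others. By duality, averaging over $\xi$ therefore replaces each composition with $\Phi_{-r}$ by $S_r$. The averaged series is the iteration series of $f$, so $\int g\,d\xi=f$.

Put $h=g/M$ and write $h(t,y)=h(t,y(t))$. Then $0\le h\le A$ for some constant $A\ge1$, and $\int h\,dm$ and $\int wh\,dm$ are conserved. Along almost every line,
$$\frac{dh}{dt}=\int((v_*-v)\cdot\omega)_+\big[h(x,v',\xi)h(x,v_*',\xi_*)-h(x,v,\xi)h(x,v_*,\xi_*)\big]M(v_*)\,d\omega\,dv_*\,d\xi_*.\tag{1}$$

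### Insertion weights

Let $\eta=(\eta_t)$ be the gas with its tapes, and $\mathbb P$ its law. Fix a positive Borel version of $h_0=f_0/M$. Relative to the Poisson process of intensity $\mu m$, the law of $\eta_t$ has density proportional to
$$D_t(\eta)=\prod_{z\in\Phi_{-t}\eta}h_0(z).$$
We set $D_t=0$ if spheres overlap or the backward flow is undefined. Define
$$\lambda_t(Z\mid\eta)=D_t(\eta+Z)/D_t(\eta).$$
For a family $Y$ of lines, write $\lambda_t(Y)=\lambda_t(Y(t)\mid\eta_t)$. For a particle $j$ of the gas, write $\lambda_t[j]=\lambda_t(z_j(t)\mid\eta_t-j)$.

The basic property of $\lambda$ is that **$\lambda_t(Z_t\mid\eta_t)$ is constant as long as $Z$ and $\eta$ evolve without touching each other.** Here two trajectories *touch* at distance at most $\varepsilon$. They are in *contact* at distance exactly $\varepsilon$.

The definition gives the Georgii–Nguyen–Zessin identity [16]:
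$$\mathbb E\sum_{Z\subset\eta_t,\ |Z|=k}F(Z,\eta_t-Z)=\frac{\mu^k}{k!}\int\mathbb E[\lambda_t(Z\mid\eta_t)F(Z,\eta_t)]\,m^k(dZ).\tag{2}$$
Thus $f_k^\varepsilon$ is the tape average of $M^{\otimes k}\mathbb E\lambda_t$. Since $\lambda_0\le h_0^{\otimes k}$, and particle number and weight are conserved,
$$\int\mathbb E\lambda_t\,dm^k\le\Big(\int h_0\,dm\Big)^k,\qquad \mu^{-1}\mathbb EW(\eta)=\int w\,\mathbb E\lambda_t\,dm\le\int wh_0\,dm.\tag{3}$$

### Grafts

Let $y(s)=(x,v,\xi)$. A *graft* on $y$ has parameters $\mathsf g=(s,\omega,v_*,\xi_*)$ and measure
$$G_y(d\mathsf g)=|(v_*-v)\cdot\omega|\,\mathbf 1_\Omega(x+\varepsilon\omega)\,M(v_*)\,ds\,d\omega\,dv_*\,d\xi_*.$$
It creates three lines $y_*,y',y_*'$, whose states at time $s$ are
$$(x+\varepsilon\omega,v_*,\xi_*),\qquad(x,v',\xi),\qquad(x+\varepsilon\omega,v_*',\xi_*).$$
The four lines form a *node*. Of the pairs $(y,y_*)$ and $(y',y_*')$, the approaching one is *incoming* and the receding one is *outgoing*. The graft itself is called outgoing or incoming according to the pair $(y,y_*)$.

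The measure $\Gamma=m(dy)G_y(d\mathsf g)$ is invariant under exchanging the two particles and under scattering. So the marginal of $s$ together with any one of the four lines is at most $Cw\,ds\,dm$.

The flux formula says that $G_y$ is the measure $\mu\,m(dy_*)$, counted once for each contact of $y_*$ with $y$. Apply this formula along each gas trajectory, and then apply (2) at each time. For almost every $y$ we obtain
$$\mathbb E\sum_{\text{contacts }(s,j)\text{ of }y\text{ with }\eta}F(\mathsf g,\eta_s-j)=\int\mathbb E[\lambda_s(y_*)F(\mathsf g,\eta_s)]\,G_y(d\mathsf g).\tag{4}$$
The expected number of contacts has bounded $m$-integral, by (3).

**Lemma 2.** *Let $q\ge0$ be a function of lines. Suppose that $\int q(y)wM\,dv\,d\xi\le c$ for all $t\in I$ and $x\in\Omega$, where $y(t)=(x,v,\xi)$. For a Lipschitz curve $\gamma$ on the interval $I$, the lines that come within $2\varepsilon$ of $\gamma$ during $I$ have $qm$-measure at most*
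$$Cc\Big(\varepsilon^3+\varepsilon^2\int_I(1+|\dot\gamma|)\Big).$$

*Proof.* Such a line either starts within $3\varepsilon$ of $\gamma$, or satisfies $\int_I\mathbf 1_{|x_y-\gamma|\le3\varepsilon}(|v|+|\dot\gamma|)\,dt\ge\varepsilon$. Integrate against $qm$. ∎

In particular, for each fixed $p$,
$$(w^pm\otimes\mathbb P)(y\text{ touches }\eta\text{ during }I)\le C_p(\varepsilon+|I|).\tag{5}$$

## 3. Generic diagrams

Fix a sequence $\varepsilon\to0$ and a free ultrafilter on it. From now on, $\lim$ denotes the limit along this ultrafilter. It suffices to prove convergence for every such choice. All measures and functions may depend on $\varepsilon$.

Let $\nu$ have bounded mass. A set is *negligible* if its measure has limit zero. A variable $X$ is *tight* if $\lim\nu(|X|>L)\to0$ as $L\to\infty$. Tight laws have weak limits. For $X\ge0$, put
$$\langle X\rangle_\nu=\sup_L\lim\int(X\wedge L)\,d\nu.$$
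When $X$ also depends on the gas, we use the product measure $\nu\otimes\mathbb P$.

For tight $X$, this is the mean of the limiting law. It is additive, and it is unchanged by factors tending to $1$ in measure. If $0\le X_L\le X$, each $X_L$ is bounded, and $\lim\nu(X_L\ne X)\to0$, then
$$\langle X\rangle_\nu=\lim_{L\to\infty}\lim\int X_L\,d\nu.\tag{6}$$
We call $X$ *uniformly integrable* if $\langle X\rangle_\nu=\lim\int X\,d\nu<\infty$.

A random line is *diffuse* if its law has a uniformly integrable density with respect to $m$, and each moment of its speed is bounded.

A *diagram* is a finite family of lines and nodes whose incidence graph is a forest. Its *type* is its combinatorial structure. A measure $\nu$ of bounded mass on pairs (time $\sigma\le T$, diagram of a fixed type) is *generic* if:

- **(G1)** Every line is diffuse.
- **(G2)** Under the weak limit of $\nu$, any two lines have different positions at almost every time, and the laws of the node times have no atoms.
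- **(G3)** The following holds outside a negligible set. Node times lie in $(0,\sigma)$, more than $2\sqrt\varepsilon$ from each other and from $\sigma$. The lines of a node do not hit the wall within time $\sqrt\varepsilon$ of it. Two lines touch during $[0,\sigma)$, or overlap at $\sigma$, only within time $\sqrt\varepsilon$ of a common node.

A *probe* $(\sigma,Y)$ is a generic diagram without nodes. Its joint law may be singular. Any measure dominated by a generic one is generic. By Lemma 2, $m^k$ with any deterministic time is a probe.

**Lemma 3.** *Let $y,\tilde y$ be diffuse lines and $s$ a random time. Suppose that, under the weak limit, $x_y(s)\in\Omega$ and $v_y(s)$ has an absolutely continuous law given $(s,x_y(s),\xi_y(s),\tilde y)$. Then, under that limit, almost surely $x_y(t)\ne x_{\tilde y}(t)$ for all $t\in[0,T]\setminus\{s\}$.*

*Proof.* Both limiting lines are almost surely regular. Fix the conditioning variables.

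An oriented segment of $\tilde y$, together with a shift of the tape of $y$, determines a whole geometric path, because the wall rule is invertible. That path passes through $x_y(s)$ in at most countably many directions. So only countably many directions of $v_y(s)$ make the two paths share a segment.

For any other direction, the paths intersect at countably many signed arc lengths $l$ along $y$. The line $\tilde y$ visits each intersection at finitely many times $t$. A meeting at $t\ne s$ forces $|v_y|=l/(t-s)$, which leaves countably many speeds. ∎

**Lemma 4.** *If $\nu$ is generic and $y$ is one of its lines, then $\nu G_y$, restricted to $s<\sigma$, is generic.*

*Proof.* The part of $\nu$ on which the density of $y$ exceeds $L$ has small $w$-weighted mass when $L$ is large. On the rest, the law of $(y,\mathsf g)$ is at most $L\Gamma$. So the new lines are diffuse.

The weak limit of $\nu G_y$ is the weak limit of $\nu$ followed by a graft with $\varepsilon=0$. Under it, $s$ has a conditional density. Hence the node lies in $\Omega$, and by (G2) no other old line is there at time $s$.

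Write $v,v_*=c\mp rn$ with $|n|=1$. Then $v',v_*'=c\mp rn'$, where $n'$ is uniform on the sphere given $(v,v_*)$. Each new velocity is therefore absolutely continuous given the old diagram, $s$ and $\xi_*$. Since $(s,y(s))$ is itself absolutely continuous, any two new velocities are jointly absolutely continuous given $(s,x,\xi,\xi_*)$.

By Lemma 3, the only new meetings in the limit are those of the four lines at their node, where their velocities are distinct. Continuity at regular lines gives (G3) away from time $s$. Straight motion with nonzero relative velocity gives it near $s$. ∎

We record two consequences.

- If $\sigma$ and all nodes are later than $t_0$, any subfamily of the lines is a probe at time $t_0$.
- Graft on a line $y$ of a probe, and replace $y$ by the two incoming lines of the node. The result is a probe at the graft time.

## 4. The induction hypothesis

Say that **Chaos$(t)$** holds if every probe $(\sigma,Y)$ with $\sigma\le t$ and $Y=(y_1,\dots,y_k)$ satisfies the following under $\nu\otimes\mathbb P$:

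- **(a)** each $\log\lambda_\sigma(y_i)$ is tight;
- **(b)** $\lambda_\sigma(Y)/\prod_i\lambda_\sigma(y_i)\to1$ in measure;
- **(c)** $\langle\lambda_\sigma(Y)\rangle_\nu=\lim\int\prod_ih(\sigma,y_i)\,d\nu$.

Chaos$(0)$ holds: $\lambda_0(Y)=\prod h_0(y_i)$ unless $Y$ overlaps the gas, which has probability $O(\varepsilon)$. Property (a) uses $h_0>0$.

**Chaos$(T)$ implies the theorem.** Take any times $t=t_\varepsilon\le T$. Apply (c) to $m^k$ restricted to the set where $\mathbb E\lambda_t<h(t)^{\otimes k}$. This gives $\int(h(t)^{\otimes k}-\mathbb E\lambda_t)_+\,dm^k\to0$. By (3), the whole $L^1$ difference tends to zero. Now average over the tapes.

Set $b=1/10$, and define $\tau>0$ by
$$\frac{2\pi\tau}{b}\,4A\int we^{3bw}M\,dv=\frac12.\tag{7}$$
**For the rest of the paper we assume Chaos$(t_0)$ and prove Chaos$(t_1)$, where $t_1=\min(t_0+\tau,T)$.** Since $\tau$ does not depend on $t_0$, this proves the theorem.

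**Lemma 5.**

*(i) For $s\le t_0$, $\lambda_s(y)$ is uniformly integrable under $wm\otimes\mathbb P$, and $\lambda_s(y,\tilde y)$ is uniformly integrable under $m^2\otimes\mathbb P$. The first statement also holds with $s$ integrated over $[0,t_0]$.*

*(ii) Let $\nu(d\zeta)$ have bounded mass, let $\sigma(\zeta)\le t_0$, and let $\rho_\zeta(dY)$ be a kernel on $k$-tuples of lines. Suppose that $Y$ under $\nu\rho$ and $(Y,\tilde Y)$ under $\nu(\rho\otimes\rho)$ are both probes. Then for each $L$,*
$$\mathbb E\int\Big(\int[\lambda_\sigma(Y)\wedge L-A^k]\,\rho_\zeta(dY)\Big)_+\nu(d\zeta)\to0.$$

*(iii) For $a\le t_0$ and bounded $\varphi\ge0$, put*
$$N_L=\mu^{-1}\sum_j\frac{\varphi(z_j(a))}{\lambda_a[j]\vee L^{-1}}.$$
*Then $(N_L-\int\varphi\,dm)_+\to0$ in probability, for each $L$.*

*Proof.* (i) By (c) and the conservation laws for $h$, the quantity $\langle\lambda\rangle$ equals the upper bound in (3).

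(ii) Put $R_{L'}=\int\prod_i(\lambda_\sigma(y_i)\wedge L')\,d\rho$ and $R=\int\prod_ih(\sigma,y_i)\,d\rho$. Apply (b) and (c) to the probes $\nu(\rho\otimes\rho)$ and $R\nu\rho$. Both $\lim\int\mathbb ER_{L'}^2\,d\nu$ and $\lim\int R\,\mathbb ER_{L'}\,d\nu$ tend to $\lim\int R^2d\nu$ as $L'\to\infty$. Hence $\lim\|R_{L'}-R\|_2\to0$.

By (a) and (b), the limiting integral of $(\lambda_\sigma(Y)\wedge L-\prod_i(\lambda_\sigma(y_i)\wedge L'))_+$ also tends to zero. Conclude using $h\le A$.

(iii) By (2) and (a), $\lim\mathbb EN_L\to\int\varphi\,dm$ as $L\to\infty$. The diagonal part of $\mathbb EN_L^2$ is $O(\mu^{-1})$. By (2), the off-diagonal part is at most
$$\iint\varphi(z)\varphi(\tilde z)\,\mathbb E\min\Big(L^2\lambda_a(z,\tilde z),\frac{\lambda_a(z)\lambda_a(\tilde z)}{\lambda_a(z,\tilde z)}\Big)\,dm^2.$$
By (i) and (b), its limit is at most $(\int\varphi\,dm)^2$. So $\lim\|N_L-\int\varphi\,dm\|_2\to0$ as $L\to\infty$. The claim follows because $N_L$ increases with $L$. ∎

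## 5. Obstacles that may depend on the whole gas

We first prove a deterministic lemma, which handles focusing by curved walls.

**Lemma 6.** *Let $\mathcal K$ be a compact set of regular lines and let $0<t'<t_0$. Let $u_\varepsilon\ge0$ be functions on $[0,t']\times\Omega$ such that $\sup_{\varepsilon,x}\int u_\varepsilon(s,x)\,ds<\infty$ and the weak limit of $u_\varepsilon\,ds\,dx$ is at most $C_0\,ds\,dx$. For any $t_\varepsilon\in[t_0,T]$ and $p_\varepsilon\in\Omega$, with $y(t_\varepsilon)=(p_\varepsilon,v,\xi)$,*
$$\lim\int\mathbf 1_{\mathcal K}(y)\,w^3M\int_0^{t'}u_\varepsilon(s,x_y(s))\,ds\,dv\,d\xi\le C_0T\int w^3M\,dv.$$

*Proof.* Let $p=\lim p_\varepsilon$. Use the variables $s$ and $\zeta=(\theta,l,\xi)$, where $\theta=v/|v|$ and $l=|v|(t_\varepsilon-s)$. Then $x_y(s)=\Xi(p_\varepsilon,\zeta)$, the point at backward arc length $l$. This point does not depend on $s$. Since $t_\varepsilon-s\ge t_0-t'$, the density $\kappa_\varepsilon(s,l)$ of $w^3M\,dv$ in these variables is bounded, continuous and uniformly convergent.

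Let $\mathcal S$ be the closure of the set of pairs (starting point, $\zeta$) that arise from pieces of lines in $\mathcal K$. It is compact, and its elements describe pieces of regular lines. Near any element whose endpoint lies in $\Omega$, the map $\Xi$ is $C^1$. If the starting point is on the wall, this holds one-sidedly, and the path may begin with a reflection.

We claim that $\Xi(p,\cdot)$ has rank three almost everywhere on the slice $\mathcal S_p$. First take a purely specular path from a fixed point. On each flight, the derivative of (position, velocity) with respect to the initial velocity has the form $(J+rJ',J')$, where $r$ is time. The billiard flow is symplectic, so $J^TJ'$ is symmetric. Thus
$$(J+iJ')^*(J+iJ')=J^TJ+J'^TJ'>0,$$
and $\det(J+rJ')$ is a nonzero polynomial. So $(\theta,l)\mapsto\Xi$ has rank three for all but finitely many $l$.

If the path has a rough reflection, take the one nearest its endpoint. Its letter parametrizes the direction leaving that wall point, and the same argument applies from there. This proves the claim.

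Given $\delta>0$, choose finitely many continuous functions $\chi_i(\zeta)\ge0$ with
$$\sum\chi_i\le1,\qquad\int_{\mathcal S_p}\Big(1-\sum\chi_i\Big)d\zeta<\delta.$$
Choose each $\chi_i$ compactly supported in a chart where $\Xi(p',\cdot)$ can replace three of the coordinates, for all $p'$ near $p$.

By compactness of $\mathcal S$, we have $\lim\int_{\mathcal S_{p_\varepsilon}}(1-\sum\chi_i)\le\delta$. The uncovered part therefore contributes $O(\delta)$, by the bound on $\int u_\varepsilon\,ds$.

In each chart, a change of variables gives
$$\int\chi_i\kappa_\varepsilon u_\varepsilon(s,\Xi)\,ds\,d\zeta=\int k_\varepsilon u_\varepsilon\,ds\,dx,$$
with $k_\varepsilon$ continuous and uniformly convergent. The limit is at most $C_0\lim\int\chi_i\kappa_\varepsilon\,ds\,d\zeta$. Sum over $i$ and let $\delta\to0$. ∎

**Proposition 7.** *Let $\gamma_i$ be at most $|\eta|$ Lipschitz curves on intervals $I_i\subset[t_0,T]$, depending measurably but otherwise arbitrarily on $\eta$. Let $H(\eta)$ be the set of lines touching one of them. For every $K$,*
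$$\lim\mathbb E\int_{H(\eta)}w\,(\lambda_{t_0}(y)\wedge K)\,dm\le C\lim\mathbb E\,\varepsilon^2\sum_i\int_{I_i}(1+|\dot\gamma_i|),\tag{8}$$
*where $C$ depends neither on $K$ nor on the curves.*

*Proof.* **Step 1: the last contact.** If $y$ does not touch the gas during $[0,t_0]$, then $\lambda_{t_0}(y)=h_0(y)\le A$, and Lemma 2 bounds this contribution. Otherwise $\lambda_{t_0}(y)$ is zero or equals its value at the last contact $(s,j)$, which is outgoing. That value is
$$\lambda_s(y',y_*'\mid\eta_s-j)\big/\lambda_s(y_*\mid\eta_s-j).$$
Let $\Gamma'$ be $w(v)\Gamma$ restricted to outgoing grafts with $s<t_0$. By (4), the remaining contribution is at most
$$\int\mathbb E\Big[\min\big(\lambda_s(y',y_*'),K\lambda_s(y_*)\big)\mathbf 1_{H(\eta^+)}(y)\Big]d\Gamma'.\tag{9}$$
Here $\eta^+$ is the trajectory through $\eta_s+y_*(s)$. Put $H(\eta^+)=\emptyset$ if it is undefined.

**Step 2: truncation.** Partition $[0,t_0]$ into finitely many intervals. For such an interval $I$ with left endpoint $a$, let $y_j$ be the line through $z_j(a)$, and put
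$$V_I(x;\eta)=\varepsilon^{-1}\sum_j\int_I\mathbf 1_{|x-x_{y_j}(s)|\le4\varepsilon}\,ds.$$
Write $x_*=x_{y_*}(s)$, and let $I$ be the interval containing $s$. Let $\mathcal G$ be the event that:

1. $y$ and $y_*$ belong to a compact set $\mathcal K$ of regular lines;
2. $x_*$ is at least $r$ from the wall, and $s$ is at least $r$ from the partition points;
3. $y_*$ does not touch $\eta$ during $I$;
4. $\lambda_a(y_*)\ge L^{-1}$, $\ \lambda_s(y',y_*')\le L$, and $V_I(x_*;\eta^+)\le L$.

Given $\delta>0$, we can choose the partition, then $\mathcal K$ and $r$, then $L$, so that $\lim(\Gamma'\otimes\mathbb P)(\mathcal G^c)\le\delta$. Indeed, condition 3 follows from (5), and the bounds on $\lambda$ follow from Chaos$(t_0)$. For $V_I$, note that $\mathbb E\int V_I(x;\eta)\,dx\le C$ and that $x_*$ has bounded density under $\Gamma'$. The additional line $y_*\in\mathcal K$ adds a bounded amount to $V_I$.

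By Lemma 5(i), the limiting contribution of $\mathcal G^c$ to (9) tends to zero with $\delta$, for fixed $K$.

**Step 3: averaging the impact parameter.** Parametrize $\Gamma'$ by $(y_*,s,v,\xi,\omega)$, with $y(s)=(x_*+\varepsilon\omega,v,\xi)$, and restrict it by condition 2. Partition the sphere into finitely many small pieces. A *cell* fixes $(y_*,s,v,\xi)$ and the piece containing $\omega$. For a given $\eta$, the trajectory $\eta^+$ is constant on each cell.

By Lipschitz dependence near $\mathcal K$, the pieces can be chosen, independently of $\varepsilon$, with the following property: if one line $y$ of a cell is in $\mathcal K$, all lines of that cell stay within $\varepsilon$ of it on $[0,T]$.

Let $H^+$ be the set of lines coming within $2\varepsilon$ of one of the curves. Let $\Psi$ be the essential supremum of $\mathbf 1_{\mathcal G}\mathbf 1_H$ over the cell. Then
$$\mathbf 1_{\mathcal G}\mathbf 1_H\le\Psi\le\mathbf 1_{\mathcal G}\mathbf 1_{H^+}+\mathbf 1_{\mathcal G^c}.$$

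Sample $\omega$ twice, independently given the cell. The four incoming lines are diffuse. Their velocities have the form $c\pm r'n'$ and $c\pm r'\tilde n'$, where $(c,r',n',\tilde n')$ is absolutely continuous given $s$, $x_*$ and the tapes. So any two of these velocities are jointly absolutely continuous. By Lemma 3, the four lines form a probe at time $s-\sqrt\varepsilon$.

By (5), $\lambda_s(y',y_*')=\lambda_{s-\sqrt\varepsilon}(y',y_*')$ outside a negligible set. Apply Lemma 5(ii), with the cell as the parameter $\zeta$. The contribution of $\mathcal G$ to (9) is at most
$$A^2\int\mathbb E\Psi\,d\Gamma'+o(1)\le A^2\,\mathbb E\int_{H^+(\eta)}w\,q\,dm+A^2\delta+o(1).\tag{10}$$
In the last step we used (4) in reverse, with
$$q(y)=\sum_{\text{outgoing contacts }(s,j)\text{ satisfying }\mathcal G}\frac1{\lambda_s[j]}.$$

**Step 4: $q$ has bounded spatial density.** For $s\in I$, define
$$u^0(s,x)=\varepsilon^{-1}\sum_j\frac{w(y_j)\mathbf 1_{\mathcal K}(y_j)}{\lambda_a[j]\vee L^{-1}}\mathbf 1_{|x-x_{y_j}(s)|\le2\varepsilon}.$$
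Let $u(s,x)=u^0(s,x)$ if $\int_Iu^0(s',x)\,ds'\le L^2\max_{\mathcal K}w$, and let $u(s,x)=0$ otherwise.

At a contact satisfying $\mathcal G$, particle $j$ follows $y_j$ throughout $I$, and $\lambda_s[j]=\lambda_a[j]\ge L^{-1}$. For a time $\varepsilon/(w(y)w(y_j))$ after the contact, $y$ stays within $2\varepsilon$ of both $y_j$ and $x_*$. The bound on $V_I$ then shows that $u=u^0$ along this piece of $y$. These time windows are disjoint for different contacts with the same $j$. Therefore
$$q(y)\le\mathbf 1_{\mathcal K}(y)\,w(y)\int_0^{t_0-r/2}u(s,x_y(s))\,ds.\tag{11}$$

By construction, $\int u\,ds$ is uniformly bounded. Let $\psi\ge0$ be continuous, and apply Lemma 5(iii) to $\mathbf 1_{\mathcal K}(y)w(y)\int_I\psi(s,x_y(s))\,ds$ for each $I$. We get
$$\Big(\int\psi u-C_0\int_{[0,t_0]\times\Omega}\psi\Big)_+\to0\ \text{ in probability},\qquad C_0=\frac{32\pi}3\int wM\,dv.$$
Using a countable dense family of $\psi$, choose events $E_\varepsilon$ with probability tending to one on which each of these convergences is uniform. We may discard all the curves outside $E_\varepsilon$, since this changes the left side of (8) by $o(1)$.

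Lemma 6 applies to every choice of configurations in $E_\varepsilon$, times and points. With (11), it shows that $wq$ satisfies the hypothesis of Lemma 2 on $[t_0,T]$, uniformly on $E_\varepsilon$, with
$$c=C_0T\int w^3M\,dv+1.$$
This constant is independent of every truncation. Apply Lemma 2 to each curve in (10). The $\varepsilon^3$ terms vanish because $\mathbb E|\eta|\le C\mu$. Finally let $\delta\to0$. ∎

## 6. Almost all particles lie in small tree clusters

A configuration $Z$ at time $t_0$ is a *tree cluster* if, when it evolves alone, its first $|Z|-1$ collisions occur before $t_1$ and connect it. Its diagram has these collisions as nodes. Its lines are the extensions of the trajectory pieces before, between and after them. Define
$$\mathcal T(dZ)=\sum_n\frac{\mu^{n-1}}{n!}\,m^n(dZ)\,\mathbf 1_{Z\text{ is a tree cluster}}.$$

We parametrize these clusters by grafts at times in $(t_0,t_1)$. A *backward growth* on a line $y$ from time $s$ is either empty, or consists of:

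- an outgoing graft at a time $s'<s$;
- backward growths on $y'$ and $y_*'$ from time $s'$;
- a forward growth on $y_*$ from time $s'$.

*Forward growths* are defined by reversing time. All growths are finite and carry the product of their graft measures. Let $\rho_y$ be the measure of a backward growth on $y$ from $t_1$ together with a forward growth on $y$ from $t_0$. For the resulting diagram, $Z$ denotes the states at $t_0$ of the lines that are outgoing at no node.

**Lemma 8.** *The measure $\mathcal T$, summed over the choice of a marked line $y$, is the restriction of $m(dy)\rho_y$ to diagrams of tree clusters. In particular, $\mathcal T$ restricted to a type is generic, with $\sigma=t_1$.*

*Proof.* We use induction on $|Z|$. Mark an incoming line $y$ of the last collision. Deleting that collision leaves two tree clusters, marked by $y$ and $y_*$, with measure $\mu\,\mathcal T\otimes\mathcal T$. The induction hypothesis and the flux formula turn this into the measure $m(dy)G_y$ with the two clusters attached. By the symmetries of $\Gamma$, moving the mark across a node preserves the measure. This gives the statement for every mark. Genericity follows from Lemma 4. ∎

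**Lemma 9.** *Make $n$ grafts at monotone times in $(t_0,t_1)$. Suppose the $k$-th graft is made on any one of a set of lines of total weight at most $W_0+w_1+\dots+w_{k-1}$. Suppose it carries additional data, including the number $w_k\ge0$, with a measure $\kappa_{y_*}$ satisfying*
$$\int e^{bw_k}d\kappa_{y_*}\le4Ae^{3bw(v_*)}.$$
*Then the total mass is at most $2^{-n}e^{bW_0}$. Moreover,*
$$\int A^{|Z|}e^{bW(Z)}\,d\rho_y\le4Ae^{3bw(y)}.\tag{12}$$

*Proof.* We have $\int|(v_*-v)\cdot\omega|\,d\omega\le2\pi w(v)w(v_*)$. The choices of lines thus contribute at most $W^n\le n!\,b^{-n}e^{bW}$, where $W=W_0+\sum w_k$. The ordered times contribute at most $\tau^n/n!$. Integrate the remaining variables, last graft first, and use (7).

For (12), note that each graft adds one particle and weight $w(v_*)$ to $Z$. Give each graft the factor $Ae^{bw(v_*)}$. We claim that a growth in one direction then has mass at most $2e^{bw(y)}$.

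Induct on the permitted number of successive changes of direction. Order the grafts in the initial direction by time. Each increases the available weight by $w_k=w(v_*)$, and carries data of mass at most $Ae^{bw(v_*)}\cdot2e^{bw(v_*)}$. The first part of the lemma, summed over $n$, proves the claim. Multiplying the bounds for the two growths by $Ae^{bw(y)}$ gives (12). ∎

A *component at time $t$* is a connected component of the graph of collisions of the gas during $(t_0,t]$. We identify it with its configuration $Z$ at time $t_0$. Call it *$K$-controlled* if it has had exactly $|Z|-1$ collisions and
$$|Z|\le K,\qquad\lambda_{t_0}(Z\mid\eta-Z)\le K.$$
Let $B_K(t)$ be the union of the components at time $t$ that contain a component, at some time in $[t_0,t]$, which is not $K$-controlled. This set increases with $t$. Put
$$\delta_K(t)=\lim\mu^{-1}\mathbb EW(B_K(t)).$$

**Proposition 10.** *$\delta_K(t_1)\to0$ as $K\to\infty$.*

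*Proof.* By (2) and Lemma 5(i), $\delta_K(t_0)\to0$. Components conserve weight. So $W(B_K)$ increases only when a $K$-controlled component $Z$ enters $B_K$ at a collision.

Remove $Z$ using (2). The normalized expected increase up to time $t$ is at most
$$\int_{|Z|\le K}W(Z)\,\mathbb E\big[\lambda_{t_0}(Z)\mathbf 1_{\lambda_{t_0}(Z)\le K}\,\mathbf 1_{Z\text{ so enters }B_K\text{ in }\eta+Z\text{ by time }t}\big]\,\mathcal T(dZ).$$
Until the entry time $s$, the configurations $Z$ and $\eta$ evolve separately. There are three cases.

*Case 1: the collision is internal to $Z$.* By (G3), outside a negligible set this can only involve the two outgoing lines of a node, just after that node. These lines move apart. So the contribution vanishes in the limit.

*Case 2: $Z$ hits a particle of $B_K(s)$, computed in $\eta$ without $Z$.* Take as curves the trajectories of the particles of $\eta$, from their entry into $B_K$ until time $t$. Let $H$ be the set of lines touching them. By Proposition 7, singletons $Z$ contribute at most $C\int_{t_0}^t\delta_K(s)\,ds$. The limit commutes with the time integral because the integrands are bounded and monotone in time.

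If $|Z|\ge2$, mark the line $y$ of $Z$ that is hit. It is outgoing at a node, so it is not one of the initial lines of $Z$. By Lemma 4, the initial lines of two independent such clusters grown on the same $y$ form a probe at time $t_0$. Apply Lemma 5(ii) with parameter $y$, for each of the finitely many types. By (12), the contribution is at most
$$\lim\mathbb E\int_H\Big(\int W(Z)A^{|Z|}d\rho_y\Big)dm\le C\lim\mathbb E\int_He^{3bw}dm.$$
By Lemma 2, this is again at most $C\int_{t_0}^t\delta_K(s)\,ds$.

*Case 3: $Z$ hits a $K$-controlled component $Z'$ of $\eta$.* Remove $Z'$ as well, using (2). The union $Z''=Z+Z'$ is a tree cluster with $|Z''|\le2K$ and $\lambda_{t_0}(Z'')\le K^2$. Its last collision determines the unordered pair $\{Z,Z'\}$.

Since $Z$ enters $B_K$, the following event $F_K$ occurs: either $|Z''|>K$, or $\lambda_{t_0}(Z'')/\lambda_{t_0}(Z''-U)>K$ for some $U\subset Z''$. So the contribution is at most
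$$2\sum_{\text{types}}\langle\lambda_{t_0}(Z'')\mathbf 1_{F_K}\rangle_{W\mathcal T}.$$
Each term tends to zero as $K\to\infty$, by Chaos$(t_0)$. The series without the indicators converges, by (c) and (12). Hence the sum tends to zero.

Altogether,
$$\delta_K(t)\le e_K+C\int_{t_0}^t\delta_K(s)\,ds,$$
where $e_K\to0$ and $C$ is independent of $K$. Apply Gronwall's lemma. ∎

The weight of $B_K(t_1)$ is conserved throughout the layer. Lemma 2 therefore gives, for every diffuse line $y$,
$$\lim_{K\to\infty}\lim(\nu\otimes\mathbb P)\big(y\text{ touches a particle of }B_K(t_1)\text{ during }[t_0,t_1]\big)=0.\tag{13}$$

## 7. Inserting particles changes finitely many trajectories

Call a diagram *oriented* if no line is incoming at two nodes. Its *top lines* are those incoming at no node.

Outside a negligible set, the backward hard-sphere evolution of a set of top lines of a generic oriented diagram follows lines of the diagram. Indeed, by (G3) an interaction can occur only near a node. The incoming lines of that node cannot have appeared yet. If both outgoing lines are present, they collide at the node and are replaced by the incoming ones. Otherwise nothing happens.

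**Proposition 11.** *Let $\nu$ be generic and oriented, with $t_0<\sigma\le t_1$ and all nodes later than $t_0$. Let $Y$ be a family of top lines.*

*(i) $\log\lambda_\sigma(Y)$ is tight.*

*(ii) On $[t_0,\sigma]$, the backward evolution of $\eta_\sigma+Y(\sigma)$ follows trajectories of $\eta$ and a tight number of additional straight segments.*

*(iii) If $(\sigma,Y)$ is a probe, then (b) holds, and*
$$\langle\lambda_\sigma(Y)\rangle_\nu\le2A^{|Y|}\lim\int e^{bW(Y)}d\nu.\tag{14}$$

*Proof.* By truncation, we may assume that $W(Y)$ is bounded.

**The exploration.** Start with $Y_0=Y(\sigma)$, $\eta^0=\eta$ and $s_0=\sigma$. At step $n$, evolve $Y_{n-1}$ backward on its own. Stop if it does not touch $\eta^{n-1}$ during $[t_0,\sigma]$. Otherwise let $s_n$ be the latest touching time, and let $Z_n$ be the component at time $\sigma$ of the particle touched. Set
$$Y_n=Y_{n-1}+Z_n(\sigma),\qquad\eta^n=\eta^{n-1}-Z_n.$$
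Removing a component does not change the other trajectories on $[t_0,\sigma]$, so $s_n\le s_{n-1}$.

Put $U=Z_1+\dots+Z_n$ and $U'=\Phi_{t_0-\sigma}Y_n$. If the exploration stops after $n$ steps, then
$$\lambda_\sigma(Y\mid\eta)=\frac{\lambda_{t_0}(U'\mid\eta^n)}{\lambda_{t_0}(U\mid\eta^n)}.\tag{15}$$

**Reference measures.** Let $\nu_0=\nu$. To obtain $\nu_n$ from $\nu_{n-1}$, make an outgoing graft at a time $s_n\in(t_0,s_{n-1})$ on one of the lines then followed by $Y_{n-1}$. Attach to $y_*$ a cluster $Z_n$ with measure $\rho_{y_*}$ and with nodes before $\sigma$. At each stage, discard the negligible set in (G3).

On each type, $\nu_n$ is generic and oriented. Lemma 9, with $w_k=W(Z_k)$, gives
$$\int A^{|U|}d\nu_n\le2^{-n}\int e^{bW(Y)}d\nu.\tag{16}$$

**Claim.** On the event that at least $n$ steps are made, $|U|$ and $\lambda_{t_0}(U\mid\eta^n)$ are tight. Outside a negligible set, the joint law of the diagram and $\eta^n$ is at most
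$$\lambda_{t_0}(U\mid\eta)\ \nu_n\otimes\mathbb P.\tag{17}$$

Given the claim for $n$, statements of tightness or negligibility under $\nu_n\otimes\mathbb P$, type by type, transfer to the actual exploration.

The claim is trivial for $n=0$. Assume it for $n-1$. By (13) and this transfer, $Z_n$ is $K$-controlled in $\eta^{n-1}$, except on a set whose limiting measure tends to zero as $K\to\infty$. Since
$$\lambda_{t_0}(U\mid\eta^n)=\lambda_{t_0}(U-Z_n\mid\eta^{n-1})\,\lambda_{t_0}(Z_n\mid\eta^n),$$
the tightness statements follow.

A touch at time $\sigma$ is negligible. Indeed, by (2), Lemma 8 and (12), the expected number of $K$-controlled components having a particle in a given $\varepsilon$-ball at a given time is $O(K\mu\varepsilon^3)$.

So the touch is an outgoing contact. Remove $Z_n$ by (2), mark the line touched, and apply Lemma 8 and the flux formula. This produces the graft and the cluster in the definition of $\nu_n$. Grazing contacts and ties between contact times have measure zero. Dropping the remaining constraints gives (17). The failure of (G3) is negligible, by Lemma 4 and the tightness just proved. This proves the claim.

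**Conclusion.** Under $\nu_n$, every subfamily of the lines is a probe at time $t_0$. By (17), (c) and (16), the limiting measure of the event that at least $n$ steps are made is at most $2^{-n}\lim\int e^{bW(Y)}d\nu$. So the number of steps is tight. This proves (ii), since each diffuse line has a tight number of flights. Statement (i) follows from (15) and Chaos$(t_0)$.

If $Y=(y_1,\dots,y_k)$ is a probe, the final diagram has $k$ connected pieces, which do not touch each other before $\sigma$. Write $U=\sum U_i$ and $U'=\sum U_i'$ accordingly. When only $y_i$ is inserted, the clusters in the other pieces keep their original trajectories. Thus
$$\lambda_\sigma(y_i\mid\eta)=\frac{\lambda_{t_0}(U_i'+\sum_{j\ne i}U_j\mid\eta^n)}{\lambda_{t_0}(U\mid\eta^n)}.$$
Factorize these expressions and (15) using (b) at time $t_0$. This gives (b) at time $\sigma$.

Finally, integrate (15) against (17), on the sets where $n$, $|U|$ and the logarithms of both weights are bounded. The denominator cancels. By (6) and (c) at time $t_0$,
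$$\langle\lambda_\sigma(Y)\rangle_\nu\le\sum_n\lim\int A^{|Y|+|U|}\,d\nu_n.$$
Now (16) gives (14). ∎

This proves (a) and (b) up to time $t_1$.

## 8. Identification of the limit

It remains to prove (c). Let $\nu$ be a probe with $t_0<\sigma\le t_1$. Make an outgoing graft at a time $s\in(t_0,\sigma)$ on a line of $Y$, and replace that line by the two incoming lines. Summing over the choice of line gives a probe $(s,Y^+)$, with measure $\nu^+$. Define $(s,Y^-)$ and $\nu^-$ in the same way from incoming grafts.

**Lemma 12.**
$$\langle\lambda_\sigma(Y)\rangle_\nu+\langle\lambda_s(Y^-)\rangle_{\nu^-}=\langle\lambda_{t_0}(Y)\rangle_\nu+\langle\lambda_s(Y^+)\rangle_{\nu^+}.$$

*Proof.* By (4) and diffuseness, the number of contacts between $Y$ and the gas is tight. They are almost surely non-grazing and occur at distinct times. The function $s\mapsto\lambda_s(Y)$ vanishes during overlaps and is constant between them. Hence, outside a negligible set,
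$$\lambda_\sigma(Y)+\Sigma^-=\lambda_{t_0}(Y)+\Sigma^+.\tag{18}$$
Here $\Sigma^+$ and $\Sigma^-$ are the sums, over outgoing and incoming contacts $(s,j)$ in $(t_0,\sigma)$, of
$$\lambda_s(Y^\pm\mid\eta_s-j)\big/\lambda_s[j].$$
It suffices to show that $\Sigma^\pm$ is tight and that $\langle\Sigma^\pm\rangle_\nu=\langle\lambda_s(Y^\pm)\rangle_{\nu^\pm}$.

First we show that the maximum of $\lambda_s[j]$ over all contacts is tight. By (13), we may assume that the component $Z$ of $j$ at time $s$ is $K$-controlled. Then
$$\lambda_s[j]=\frac{\lambda_{t_0}(Z\mid\eta-Z)}{\lambda_s(Z(s)-j\mid\eta_s-Z(s))},$$
and the numerator is at most $K$. By (2), Lemma 8 and the flux formula, the intensity of these contacts, together with $Z$ and $\eta-Z$, is at most $K\sum_{y\in Y}\nu G_y\rho_{y_*}\otimes\mathbb P$. Under this measure, with $|Z|\le K$, the logarithm of the denominator is tight. This is Proposition 11(i) for the diagram of $Z$ at time $s$. The assertion follows.

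Call a contact *$L$-good* if
$$L^{-1}\le\lambda_s[j]\le L,\qquad\lambda_s(Y^\pm\mid\eta_s-j)\le L,$$
and there are at most $L$ earlier contacts in $(t_0,s)$. These are conditions on $(Y,\mathsf g,\eta_s-j)$.

Under $\nu G_y\otimes\mathbb P$, they fail on a set whose limiting measure tends to zero as $L\to\infty$. For the weights, this follows from Proposition 11(i). For the number of earlier contacts, it follows from Proposition 11(ii), because two straight flights have at most two transversal contacts.

By (4), the intensity of contacts with $\lambda_s[j]\le L_0$ is at most $L_0\sum_y\nu G_y\otimes\mathbb P$. Let $L\to\infty$ and then $L_0\to\infty$. We find that all contacts are $L$-good, except on a set whose limiting measure tends to zero as $L\to\infty$.

Let $\Sigma_L^\pm$ be the sum over $L$-good contacts. It is bounded by $L^2(L+1)$. By (4),
$$\int\mathbb E\Sigma_L^\pm\,d\nu=\int\mathbb E[\lambda_s(Y^\pm)\mathbf 1_{L\text{-good}}]\,d\nu^\pm.$$
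Apply (6) to both sides. Then use additivity in (18). ∎

By (1) and the product rule, the limits of the integrals of $\prod h$ satisfy the same identity as in Lemma 12. The displacement $\varepsilon\omega$ in a graft contributes $o(1)$, by continuity of translations in $L^1$ and diffuseness. Define
$$\Delta(\nu)=\langle\lambda_\sigma(Y)\rangle_\nu-\lim\int\prod_ih(\sigma,y_i)\,d\nu.$$
The terms at time $t_0$ cancel by Chaos$(t_0)$. So, whenever the terms are finite,
$$\Delta(\nu)=\Delta(\nu^+)-\Delta(\nu^-).\tag{19}$$

Suppose that $W(Y)$ is bounded under $\nu$, and iterate (19) $n$ times. By (14), each resulting probe $(\nu',Y')$ satisfies
$$|\Delta(\nu')|\le3\lim\int A^{|Y'|}e^{bW(Y')}d\nu'.$$
Apply Lemma 9 with $w_k=w(v_*)$ and the factor $Ae^{bw(v_*)}$ for each graft. It shows that all terms are finite, and that
$$|\Delta(\nu)|\le3\cdot2^{-n}A^{|Y|}\lim\int e^{2bW(Y)}d\nu.$$
Letting $n\to\infty$ gives $\Delta(\nu)=0$. Truncating $W(Y)$ extends this to all probes.

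Thus Chaos$(t_1)$ holds. After finitely many layers we reach Chaos$(T)$, and the theorem follows as shown in Section 4. ∎
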